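\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\V}{\mathbb V}
\newcommand{\sO}{\mathcal O}
\newcommand{\sR}{\mathcal R}
\newcommand{\sV}{\mathcal V}
\newcommand{\sW}{\mathcal W}
\newcommand{\fU}{\mathfrak U}
\newcommand{\p}{\mathfrak p}
\newcommand{\ff}{\mathbf f}
\newcommand{\rT}{\mathsf T}
\newcommand{\rS}{\mathsf S}
\newcommand{\rL}{\mathsf L}
\newcommand{\rP}{\mathsf P}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\Kb}{K^{\mathrm b}}
\newcommand{\xs}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
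\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Category $\mathcal O$ for hybrid quantum groups at arbitrary roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all blocks of category $\sO$ for the hybrid quantum group, with no restriction on the order of the root of unity, on the weights, or on the ground field. Every block is derived equivalent to an affine Hecke category. Over $\C$ a block depends only on a root system and a facet, the regular blocks are given by a non-commutative Springer resolution, and all Verma multiplicities are values of generic Kazhdan--Lusztig polynomials. These results come from a single moment graph description of the deformed category, which holds over $\Z$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

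\subsection{Hybrid quantum group and its category $\sO$}
Let $\Phi$ be a finite root system with root lattice $Q$. The positive part of Gaitsgory's \textit{hybrid quantum group} \cite{Gai} is Lusztig's divided power algebra. Its negative part is the dual algebra, the De Concini--Kac form. Over a field $k$, its category $\sO_\chi$ depends on a parameter $\chi=(\zeta,t)$. Here $\zeta\in k^\times$ is the value of $q$, and the character $t:Q\to k^\times$ records the class of the weights. The weights are \textit{integral} if $t^\beta=\zeta^{2(\lambda,\beta)}$ for some $\lambda$ in the weight lattice.

Situ \cite{Si} studied integral weights over $\C$. He assumed that the order of $\zeta$ is an odd prime power, larger than the Coxeter number, and prime to the index of $Q$ in the weight lattice (and to $3$ in type $G_2$). He identified the principal block with $\Coh^G(\pi^*\mathsf A)$, where $\pi:\widetilde{\mathcal N}\to\mathfrak g$ is the Springer map and $\mathsf A$ is the non-commutative resolution of \cite{BM}. Losev \cite{Los} treated all integral blocks over $\C$ at odd order (prime to $3$ in type $G_2$), and realized each of them as a heart in a singular affine Hecke category. In \cite[\S1.6.1]{Los} he lists three settings where an analogue is expected: non-integral weights, even order, and positive characteristic.

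The equivalences of Chen--Fu \cite{CF} and Yang \cite{Ya}, with affine Lie algebra modules and with Whittaker sheaves, allow even orders in characteristic zero but exclude small ones. Vu's recent work \cite{Vu} on Harish-Chandra bimodules assumes odd order.

\subsection{Main result}
Let $\zeta$ be any root of unity in any field $k$, and let $t$ be arbitrary. Write $l_\beta$ for the order of $\zeta^{(\beta,\beta)}$. The set
$$\Phi^*=\{\,l_\beta\beta\mid\beta\in\Phi,\ t^\beta\text{ is a power of }\zeta^{(\beta,\beta)}\,\}$$
is a root system. Its affine Weyl group $\sW$ acts on $Q$, and $\sO_\chi$ is a sum of blocks $\sO^\Gamma_\chi$ indexed by the orbits. An orbit $\Gamma$ has the form $\sW/W_J$ for a set $J$ of simple affine reflections, and we call $(\Phi^*,J)$ its \textit{type}. Let $G^*$ be the simply connected complex group with root system $\Phi^*$, and let $\mathrm e$ be the order of its center. Let $\overline\rS_J$ be the category of multiplicative singular Soergel modules over $k$ (\S\ref{ss:hecke}). In characteristic zero these are ordinary singular Soergel modules.

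\begin{thmx}[=Theorems \ref{thm:coh} and \ref{thm:hecke}]\label{A}
Let $\sO^\Gamma_\chi$ be any block, of type $(\Phi^*,J)$.
\begin{enumerate}
\item If $k=\C$, the abelian category $\sO^\Gamma_\chi$, with its Verma modules, depends only on the type. If moreover $J=\emptyset$, then, with $\pi$ and $\mathsf A$ taken for $G^*$,
$$(\sO^\Gamma_\chi)^{\oplus\mathrm e}\xs\Coh^{G^*}(\pi^*\mathsf A).$$
\item For every $k$ and every $J$ there is an equivalence
$$\Db(\sO^\Gamma_\chi)\xs\Kb(\overline\rS_J)$$
that takes Verma modules to Wakimoto complexes.
\end{enumerate}
\end{thmx}

The $\mathrm e$ copies in (1) are also present in \cite{Si}, where modules are graded by the weight lattice. Part (2) covers all three settings in Losev's list. Some of the types are new even for integral weights over $\C$. For instance, in type $B_2$ a stabilizer $W_J$ of type $A_1\times A_1$ occurs when $\zeta^2$ has order $4$, and never at odd order.

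The coherent model in (1) uses Situ's theorem at one large prime. Part (2) uses neither his theorem nor Losev's. We do not construct a coherent model for singular blocks or in positive characteristic, and we do not compare our equivalences with translation functors defined by tensor products.

\subsection{Deformations and the functor $\V$}
Let $\sR=\Z[q^{\pm1}][Q]$ be the coordinate ring of the space of all parameters. Consider the graph with vertex set $Q$ in which $\mu\ne\nu$ are joined whenever $\mu-\nu$ is a multiple of a positive root $\beta$. Label this edge by $z^\beta q^{(\mu+\nu,\beta)}-1\in\sR$ and orient it by the dominance order. For an $\sR$-algebra $R$, let $\Gamma_R$ be obtained by deleting the edges whose labels become units. Following Fiebig \cite{Fie}, we attach to it an exact category $\sV(\Gamma_R)$ of lattices. Let $\sO^\Delta_R$ be the category of modules over $R$ with a Verma flag.

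\begin{thmx}[=Theorem \ref{thm:V}]\label{B}
For every generic $\sR$-algebra $R$ (\S\ref{ss:generic}), for example $R=\sR$, taking Whittaker coinvariants is an equivalence of exact categories
$$\V:\ \sO^\Delta_R\xs\sV(\Gamma_R).$$
\end{thmx}

The use of Whittaker coinvariants here, the deformation of $q$ together with the weights, and the recognition of the image of $\V$ at primes of height one are ideas from \cite{Los}. They go back to Soergel, Rouquier and \cite{AJS}. Moment graphs with the semi-infinite order were studied by Lanini \cite{Lan}, and multiplicative Soergel bimodules in \cite{BR,Eb}.

Two ingredients let us remove all restrictions. First, the Whittaker functional is nonzero on every singular vector, for every parameter (Theorem \ref{thm:sing}). To see this, we read singular vectors as twisted traces and reduce, through finite fields and the quantum Frobenius map, to Steinberg's theory of regular elements. Second, we compare the semi-infinite orientation of the graph directly with its Bruhat orientations, so that no geometry is needed for Theorem \ref{A}(2).

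\subsection{Kazhdan--Lusztig polynomial}
Let $q_{x,y}(v)$ be the generic Kazhdan--Lusztig polynomials of $\sW$, normalized as in \cite[\S7.1]{Si}. Let $w_0$ be the longest element of the Weyl group of $\Phi^*$.

\begin{thmx}[=Theorem \ref{thm:mult}]\label{C}
Let $k=\C$, and write a block as $\Gamma=\sW p$ with $p$ in the closed fundamental alcove. If $x,y\in\sW$ and $y$ is lowest in $yW_J$ for the semi-infinite order, then
$$[\Delta(xp):L(yp)]=q_{w_0x,w_0y}(1).$$
\end{thmx}

This determines the characters of all simple objects at all complex roots of unity.

\subsection{Organization of the paper}
Section \ref{s2} sets up category $\sO$ and the functor $\V$. Section \ref{s3} deals with singular vectors, and Section \ref{s4} proves Theorem \ref{B}. The two parts of Theorem \ref{A} occupy Sections \ref{s5} and \ref{s6}. Theorem \ref{C} is proved in Section \ref{s7}.

\subsection{Conventions}
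Base rings are commutative and noetherian. A subscript denotes extension of scalars. In an exact category, $\Ext$ is computed in the bounded derived category.

\section{Quantum groups and their category $\sO$}\label{s2}

\subsection{Root data}
Let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\rho$ the half sum of the positive roots. Let $(-,-)$ be the invariant form on $Q_{\mathbb R}$ for which short roots have square length $2$. Put $d_\beta=(\beta,\beta)/2$ and $q_i=q^{d_{\alpha_i}}$. We write $\le$ for the dominance order and $\hgt$ for the height, extended linearly to $Q_{\mathbb R}$.

By a \textit{hyperplane} we mean one of the $H=\{v\mid\langle v,\beta^\vee\rangle=n\}$, with $\beta\in\Phi^+$ and $n\in\Z$. Let $s_H$ be the reflection in $H$, and put $\gamma_H(v)=(\beta,v)-nd_\beta$. Let $\rL$ be the lattice of affine functions $\lambda=(\beta,-)-m/2$, with $\beta\in Q$ and $m\in\Z$. We identify $\sR$ with $\Z[\rL]$ by $e^\lambda=z^\beta q^m$, and put
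$$f_H=e^{\gamma_H}-1=z^\beta q^{2nd_\beta}-1.$$
If $\nu=s_H\mu$, then $f_H=z^\beta q^{(\mu+\nu,\beta)}-1$. A parameter $\chi=(\zeta,t)$ is the homomorphism $\sR\to k$ with $q\mapsto\zeta$ and $z^\beta\mapsto t^\beta$.

\subsection{Quantum groups}
We follow the conventions of \cite{Lus}, writing $K_\beta$ for $\tilde K_\beta$. Let $\ff$ be the $\Z[q^{\pm1}]$-form generated by the divided powers $\theta_i^{(n)}$. Let $\ff^\vee$ be the dual lattice for Lusztig's bilinear form. We regard its elements as linear functionals on $\ff$, multiplied by the transpose of the twisted coproduct $\mathsf r$.

Let $\fU^-$ be the image of $\ff^\vee$ in the negative part of the quantum group. Let $U^0=\Z[q^{\pm1}][K_\beta^2\mid\beta\in Q]$, and let $U^+$ be generated by the elements $\tilde E_i^{(n)}=K_{\alpha_i}^nE_i^{(n)}$. The hybrid quantum group is the subalgebra
$$U=\fU^-\otimes U^0\otimes U^+.$$
Passing to this even form, as in \cite{LTV}, only serves to avoid square roots of the $z^\beta$. The algebra $\fU^-$ is the form used in \cite{Gai}. It has the same specialization as the algebra generated by the $F_i$ whenever $\zeta^{2j}\ne1$ for $1\le j\le\max d_\beta$. This includes the ranges of \cite{Si,Los}.

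The dual PBW generators satisfy a straightening law over $\Z[q^{\pm1}]$, see \cite[Thm.~4.27]{Kim} and \cite[Thm.~5.2]{GY}. So $\fU^-_R$ is an iterated skew polynomial ring over $R$, with one variable of weight $-\beta$ for each $\beta\in\Phi^+$. In particular it is noetherian, it is a domain if $R$ is, and it has finite global dimension if $R$ does.

\subsection{Module categories}
Let $R$ be an $\sR$-algebra. The category $\sO_R$ consists of the $Q$-graded $U_R$-modules $M$ that are finitely generated over $\fU^-_R$ and in which $K_\beta^2$ acts on $M_\mu$ by $z^\beta q^{2(\mu-\rho,\beta)}$. For $R=k$ this is $\sO_\chi$.

Let $\Delta(\mu)=\fU_R^-m_\mu$ be the Verma module, and over a field let $L(\mu)$ be its simple quotient. A \textit{Verma flag} is a finite filtration with subquotients $\Delta(\mu)\otimes_RF$, where $F$ is finitely generated and projective. A homogeneous vector is \textit{singular} if it is killed by all $\tilde E_i^{(n)}$ with $n>0$. Let $\sO_R^{\le c}$ consist of the modules whose weights have height at most $c$.

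\begin{lem}\label{lem:basic}
\begin{enumerate}
\item A module lies in $\sO^\Delta_R$ if and only if it is projective over $\fU^-_R$. It then has a Verma flag ordered by height, with the highest factors as submodules.
\item If $\hgt\nu\le c$, the functor $M\mapsto M_\nu$ on $\sO_R^{\le c}$ is represented by a module with a Verma flag. This module commutes with base change. Its factors are $\Delta(\nu)$, once, and modules $\Delta(\mu)$ with $\mu>\nu$.
\item If $R$ has finite global dimension, then $\Db(\sO^\Delta_R)\xs\Db(\sO_R)$. The objects of $D^{\le0}(\sO_R)$ are those represented by complexes over $\sO^\Delta_R$ in degrees $\le0$.
\end{enumerate}
\end{lem}

\begin{proof}
A graded projective $\fU^-_R$-module is induced from a graded projective $R$-module. So if $\mu$ is a weight of maximal height, $M_\mu$ generates a submodule $\Delta(\mu)\otimes M_\mu$ with projective quotient. This gives (1). For (2), place the generator of $U^+_R$ in weight $\nu$, divide by the weight spaces of height $>c$, and induce from $U^0U^+$. By (2), every object is a quotient of an object of $\sO^\Delta_R$. By (1), a high enough syzygy lies in $\sO^\Delta_R$, and $\sO^\Delta_R$ is closed under kernels of surjections. This gives (3).
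\end{proof}

If $R$ is complete local, the projective cover $P^c(\nu)$ of $L(\nu)$ in $\sO^{\le c}_R$ is a summand of the module in (2). Every object of $\sO^{\le c}_R$ with a Verma flag has a finite resolution by sums of these, because the minimal height of a Verma factor increases at each step.

\subsection{Verma modules}
\begin{lem}
Let $u\in\ff^\vee_\eta\otimes R$ and $c_i=z^{\alpha_i}q^{(2\mu-\eta,\alpha_i)}$. Up to a power of $q$, we have $\tilde E_i^{(n)}um_\mu=u'm_\mu$, where
\begin{equation}\label{eq:E}
u'(y)=\sum_{a+b=n}(-1)^b\,c_i^a\,q_i^{a(n-1)}\,u\big(\theta_i^{(a)}y\,\theta_i^{(b)}\big).
\end{equation}
\end{lem}

\begin{proof}
We may work over $\mathbb Q(q)$ and assume that $K_{\alpha_i}$ acts on $m_\mu$ by a scalar $\kappa$. By \cite[1.2.13 and 3.1.6]{Lus}, $E_i$ acts as $q_i^{-1}(A-B)$, where
$$(Au)(y)=\kappa q^{-(\alpha_i,\deg y)}u(\theta_iy),\qquad(Bu)(y)=\kappa^{-1}u(y\theta_i).$$
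Since $AB=q_i^2BA$, we have $(A-B)^{(n)}=\sum(-1)^bq_i^{-ab}A^{(a)}B^{(b)}$. Now substitute $\deg y=\eta-n\alpha_i$ and $\kappa^2=z^{\alpha_i}q^{2(\mu,\alpha_i)}q_i^{-2}$.
\end{proof}

The Shapovalov pairing $U^+_\eta\times\Delta(\mu)_{\mu-\eta}\to Rm_\mu$ is given by the action. Let $\mathrm{par}$ be Kostant's partition function.

\begin{lem}\label{lem:det}
Up to a unit, the determinant of this pairing is
$$\prod_{H:\ s_H\mu<\mu}f_H^{\,\mathrm{par}(\eta-\mu+s_H\mu)}.$$
\end{lem}

\begin{proof}
Take $R=\sR$. By \cite[Prop.~1.9]{DK}, the formula holds up to a monomial in $z$ and a factor in $\mathbb Q(q)^\times$. By \eqref{eq:E}, the pairing is polynomial in the $z^{\alpha_i}$. When they are all set to zero, a monomial in the $\tilde E_i^{(n)}$ pairs with $u$ to give a unit times the value of $u$ on the same monomial in the $\theta_i^{(n)}$. So the pairing becomes perfect, and the constant term of the determinant is a unit. The constant term of the displayed product is $\pm1$, and the claim follows.
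\end{proof}

\subsection{Functor $\V$}
For $\eta=\sum n_i\alpha_i\ge0$, put $\theta^{(\eta)}=\theta_1^{(n_1)}\cdots\theta_r^{(n_r)}$. For $u\in\ff^\vee_\eta$, put $\psi(u)=u(\theta^{(\eta)})$. Define a bilinear form on $Q$ by $\mathsf b(\alpha_i,\alpha_i)=d_{\alpha_i}$ and, for $i<j$, by $\mathsf b(\alpha_j,\alpha_i)=(\alpha_i,\alpha_j)$ and $\mathsf b(\alpha_i,\alpha_j)=0$. By \cite[1.4.2]{Lus},
$$\mathsf r(\theta^{(\eta)})=\sum_{\eta'+\eta''=\eta}q^{\mathsf b(\eta',\eta'')}\theta^{(\eta')}\otimes\theta^{(\eta'')}.$$
Hence
\begin{equation}\label{eq:psi}
\psi(uu')=q^{\mathsf b(\deg u,\deg u')}\psi(u)\psi(u').
\end{equation}
Thus $\psi$ is a character of $\fU^-$ for the twisted product $q^{-\mathsf b(\deg u,\deg u')}uu'$, a device due to Sevostyanov \cite{Sev}. The twisted algebra acts on any graded module $M$ by $q^{\mathsf b(\deg u,\mu)}um$ for $m\in M_\mu$.

Let $\V M$ be the $\psi$-coinvariants of this action, and write $\psi:M\to\V M$ for the projection. The functor $\V$ is right exact and commutes with tensor products over $R$. It is exact on $\sO^\Delta_R$. We have $\V\Delta(\mu)=R$, and $\psi(um_\mu)$ is a unit multiple of $\psi(u)$.

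\section{Singular vectors}\label{s3}

\begin{thm}\label{thm:sing}
Let $k$ be any field with a homomorphism $\sR\to k$. If $um_\mu\in\Delta(\mu)_k$ is a nonzero singular vector, then $\psi(u)\ne0$.
\end{thm}

\subsection{Twisted traces}
A homogeneous functional $u$ on a graded algebra is a \textit{twisted trace} if there is a character $\sigma$ of the grading lattice with $u(yx)=\sigma(\deg x)u(xy)$ for all homogeneous $x,y$.

\begin{lem}\label{lem:trace}
If $um_\mu$ is singular, then $u$ is a twisted trace on $\ff_k$.
\end{lem}

\begin{proof}
It suffices to show that $u(y\theta_i^{(n)})=c_i^nu(\theta_i^{(n)}y)$, which we do by induction on $n$. For $a+b=n$ and $b<n$, the induction hypothesis gives
$$u(\theta_i^{(a)}y\theta_i^{(b)})=c_i^b\,\genfrac{[}{]}{0pt}{}{n}{a}_i\,u(\theta_i^{(n)}y).$$
Insert this into \eqref{eq:E} and use the identity $\sum_{a+b=n}(-1)^bq_i^{a(n-1)}\genfrac{[}{]}{0pt}{}{n}{a}_i=0$.
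\end{proof}

\begin{lem}\label{lem:classical}
Let $B=TN$ be a Borel subgroup of an adjoint semisimple group over an algebraically closed field. Let $x_i:\mathbb G_a\to N$ be the simple root subgroups. If $u\in k[N]$ is a nonzero twisted trace on the distribution algebra of $N$, then $u(x_1(1)\cdots x_r(1))\ne0$.
\end{lem}

\begin{proof}
View $\sigma$ as a point of $T$. The trace condition says that $u(hg)=u(\sigma g\sigma^{-1}h)$ for $g,h\in N$. So the function $\sigma^{-1}h\mapsto u(h)$ on $\sigma^{-1}N$ is invariant under conjugation by $N$. Being homogeneous, it is semi-invariant under $B$.

The element $g_0=\sigma^{-1}x_1(1)\cdots x_r(1)$ lies in the Bruhat cell $B^-s_1\cdots s_rB^-$ of a Coxeter element. Every element of such a cell is conjugate into Steinberg's cross-section \cite[Thm.~3.6]{HL}. It therefore has a centralizer of dimension $r$, in any characteristic \cite[Thm.~1.4]{St1}. So the $B$-class of $g_0$ has dimension at least $\dim N$ and is dense in $\sigma^{-1}N$. A nonzero semi-invariant function cannot vanish on it.
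\end{proof}

\subsection{Quantum Frobenius}
Suppose that $q\in k$ is a root of unity, and let $l_i$ be the order of $q_i^2$. Let $\ff^*$ be the algebra attached to the simple roots $l_i\alpha_i$, with generators $\vartheta_i$. This root system has the same Weyl group as $\Phi$. There is a graded surjective algebra homomorphism
$$\mathrm{Fr}:\ff_k\to\ff^*_k,\qquad\theta_i^{(n)}\mapsto\begin{cases}\vartheta_i^{(n/l_i)}&\text{if }l_i\mid n,\\0&\text{otherwise}.\end{cases}$$
This is \cite[Thm.~35.1.7]{Lus}. The restriction on small orders made there is unnecessary in finite type. This is stated in \cite[35.5.2]{Lus} and was verified by Kaneda, see \cite[\S3]{McG}; another proof is in \cite{Len}. Since $\mathrm{Fr}$ respects the divided power generators, it is defined over the cyclotomic integers, and hence over $k$.

The parameters $q_i^{l_i^2}$ of $\ff_k^*$ are $\pm1$. For the twisted product $x*y=q^{\mathsf b(\deg x,\deg y)}xy$, the $\vartheta_i^{(n)}$ are ordinary divided powers and satisfy the classical Serre relations. So $(\ff^*_k,*)$ is the distribution algebra of a maximal unipotent subgroup (compare \cite[33.2]{Lus}). A twisted trace of degree $\eta$ remains one for $*$, because for $\deg x+\deg y=\eta$ the exponent
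$$\mathsf b(\deg y,\deg x)-\mathsf b(\deg x,\deg y)=\mathsf b(\eta,\deg x)-\mathsf b(\deg x,\eta)$$
is linear in $\deg x$.

\begin{proof}[Proof of Theorem \ref{thm:sing}]
\textit{Step 1.} Fix $\mu$ and $\eta>0$. The theorem says that the map $u\mapsto(\psi(u),(\tilde E_i^{(n)}um_\mu)_{i,n})$ between finite free $\sR$-modules is injective on every fiber. The locus where this fails is closed, and closed points of $\operatorname{Spec}\sR$ have finite residue fields. So we may assume that $k=\overline{\mathbb F}_p$. Then $q$ is a root of unity.

\textit{Step 2.} Let $Z\subset\fU^-_k$ be the graded space of functionals that factor through $\mathrm{Fr}$. The kernel of $\mathrm{Fr}$ is a two-sided ideal, so $Zm_\mu$ is stable under $U^+$ by \eqref{eq:E}. The same is true of $\fU^-_kum_\mu$, because $um_\mu$ is singular.

Grade everything by height. The Hilbert series of $Z$ has a pole of order $|\Phi^+|$ at $1$. Since $\fU^-_k$ is a domain, the Hilbert series of $\fU^-_k/\fU^-_ku$ is $(1-x^{\hgt\eta})\prod_{\beta>0}(1-x^{\hgt\beta})^{-1}$, whose pole has order $|\Phi^+|-1$. Therefore $Z\cap\fU^-_ku\ne0$. A nonzero homogeneous element $u'$ of minimal height in this intersection gives a singular vector.

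\textit{Step 3.} By Lemma \ref{lem:trace}, $u'$ is a twisted trace on $\ff^*_k$, hence on the distribution algebra $(\ff^*_k,*)$. As a function on the unipotent group, its value at $x_1(1)\cdots x_r(1)$ is a nonzero multiple of $\psi(u')$. So $\psi(u')\ne0$ by Lemma \ref{lem:classical}. Since $u'\in\fU_k^-u$, equation \eqref{eq:psi} gives $\psi(u)\ne0$.
\end{proof}

\begin{cor}\label{cor:split}
For $M\in\sO^\Delta_R$ and $\nu\in Q$, the map
$$\Psi=(\psi,\tilde E_i^{(n)}):\ M_\nu\longrightarrow\V M\oplus\bigoplus_{i,\,n>0}M_{\nu+n\alpha_i}$$
is a split injection of finitely generated projective $R$-modules.
\end{cor}

\begin{proof}
It is enough to prove injectivity over a field. A nonzero singular vector has nonzero image in some subquotient of a Verma flag. Apply Theorem \ref{thm:sing} there, and use the exactness of $\V$.
\end{proof}

\section{Equivalence $\V$}\label{s4}
In this section $R$ is a normal domain with fraction field $\K$.

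\subsection{Lattices on a moment graph}
A \textit{moment graph} $\Gamma$ is a graph whose edges are oriented ``upwards'', without oriented cycles, and labelled by nonzero non-units of $R$. We require that no prime $\p$ of height one contains the labels of two edges with a common vertex. If we keep only the edges with label in $\p$, the resulting \textit{$\p$-components} have one or two vertices.

A \textit{lattice} is a finitely generated torsion-free $R$-module $X$ with a grading $X_\K=\bigoplus_{x\in\Gamma}X_\K^x$. Morphisms are $R$-linear maps that respect the grading. Let $\sV(\Gamma)$ be the category of lattices with the following two properties (compare \cite[\S4]{Fie}).
\begin{itemize}
\item[(V1)] For each $\p$ of height one, $X_\p$ is the direct sum of its parts on the $\p$-components. On a component $\{x,y\}$ with label $f$, it is stable under $f\cdot\mathrm{pr}_x$.
\item[(V2)] For some total order on the support of $X$ that is compatible with the edges, all the modules
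$$X_{[x]}=\Big(X\cap\bigoplus_{y\succeq x}X^y_\K\Big)\Big/\Big(X\cap\bigoplus_{y\succ x}X^y_\K\Big)\subset X_\K^x$$
are projective.
\end{itemize}

\begin{lem}
For $X\in\sV(\Gamma)$, the modules $X_{[x]}$ do not depend on the total order.
\end{lem}

\begin{proof}
Two compatible orders are connected by swaps of consecutive vertices $x,y$ that are not joined by an edge. The subquotient $Y$ of $X$ on such a pair is projective, so $Y=\bigcap_\p Y_\p$. By (V1), $\mathrm{pr}_x$ preserves each $Y_\p$. Hence $Y=X_{[x]}\oplus X_{[y]}$, and the swap changes nothing.
\end{proof}

A complex $0\to X\to Y\to Z\to0$ is \textit{admissible} if it is exact on all the pieces $(-)_{[x]}$. Pull-backs and push-outs of admissible sequences, formed in $R$-modules, again satisfy (V1) and (V2). So $\sV(\Gamma)$ is an exact category. Membership in it and admissibility depend only on the subgraph spanned by the supports, and on its labels up to units. The argument of the lemma also shows that $\sV(\Gamma)$ is the direct sum of the categories of the connected components of $\Gamma$.

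Let $\Omega$ be a downward closed set of vertices. Let $X^\Omega$ be the image of $X$ in $\bigoplus_{x\in\Omega}X_\K^x$. The functor $X\mapsto X^\Omega$ is exact and left adjoint to the inclusion of $\sV(\Omega)$. Hence
\begin{equation}\label{eq:trunc}
\Ext^i_{\sV(\Gamma)}(X,Y)=\Ext^i_{\sV(\Omega)}(X^\Omega,Y)\qquad\text{for }Y\in\sV(\Omega).
\end{equation}

\subsection{Generic rings}\label{ss:generic}
A normal domain $R$ over $\sR$ is \textit{generic} if all $f_H$ are nonzero in $R$ and no prime of height one contains $f_H$ for two different $H$. The functions $\gamma_H$ are pairwise linearly independent. So $\sR$ is generic, and so is the completion of $\sR\otimes k$ at any parameter $\chi$. For generic $R$, the graph $\Gamma_R$ is a moment graph: it has an edge from $s_H\mu$ up to $\mu$, labelled $f_H$, whenever $s_H\mu<\mu$ and $f_H\notin R^\times$.

Over $\K$ the Verma modules are simple, by Lemma \ref{lem:det}. Moreover, any extension $M$ of $\Delta(\nu)_\K$ by $\Delta(\mu)_\K$ splits. If $\nu\not<\mu$, the highest vector lifts to a singular vector. If $\nu<\mu$, the submodule $\{m\mid(U^+m)_\mu=0\}$ is a complement, by Lemma \ref{lem:det}. So for $M\in\sO^\Delta_R$, the isotypic decomposition of $M_\K$ makes $\V M$ a lattice on $\Gamma_R$.

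For $M\in\sO^\Delta_R$, let $D_\nu(M)$ be the module of singular vectors of weight $\nu$ in $M_\K/M$. By Corollary \ref{cor:split},
\begin{equation}\label{eq:inj}
\psi:\ D_\nu(M)\longrightarrow\V M\otimes_R\K/R\quad\text{is injective.}
\end{equation}
Suppose that $\Delta(\nu)$ is not a factor of $M$, and let $F$ be projective. A map $\xi:F\to D_\nu(M)$ gives a morphism $\Delta(\nu)\otimes F\to M_\K/M$. Pulling back $M_\K\to M_\K/M$ along it gives an extension $M_\xi$ of $\Delta(\nu)\otimes F$ by $M$. Every extension arises in this way, since it splits over $\K$. We have
\begin{equation}\label{eq:ext}
\V M_\xi=\{(x,y)\in\V M_\K\oplus F\mid x\equiv\psi\xi(y)\bmod\V M\}.
\end{equation}

\begin{lem}\label{lem:dvr}
Let $R$ be a generic discrete valuation ring, and let $\nu\ne\mu$. If there is an edge from $\nu$ up to $\mu$ with label $f$, then $\psi:D_\nu(\Delta(\mu))\xs f^{-1}R/R$. Otherwise $D_\nu(\Delta(\mu))=0$.
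\end{lem}

\begin{proof}
The set $\nabla=\{m\in\Delta(\mu)_\K\mid(U^+m)_\mu\subset Rm_\mu\}$ is a submodule. Put $C=\nabla/\Delta(\mu)$. Then $D_\nu(\Delta(\mu))$ is the set of singular vectors in $C_\nu$, and the length of $C_\nu$ is the valuation of the Shapovalov determinant. So $C=0$ unless there is an edge from some $\nu_0$ up to $\mu$. In that case let $f$ be its label and $a$ the valuation of $f$. By Lemma \ref{lem:det}, the lengths of the weight spaces of $C$ are $a$ times the ranks of those of $\Delta(\nu_0)$.

No other edge meets $\nu_0$, so $\Delta(\nu_0)$ is simple over the residue field. A composition series of $C_{\nu_0}$ therefore generates a filtration whose $a$ subquotients are copies of this simple module. By counting lengths, the filtration exhausts $C$. So the singular vectors of $C$ are exactly $C_{\nu_0}$. This module has length $a$ and embeds in $\K/R$ by \eqref{eq:inj}, so its image is $f^{-1}R/R$.
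\end{proof}

\subsection{Proof of the equivalence}
\begin{thm}\label{thm:V}
If $R$ is generic, then $\V:\sO^\Delta_R\to\sV(\Gamma_R)$ is an equivalence of exact categories.
\end{thm}

\begin{proof}
\textit{Step 1: $\V M$ lies in $\sV(\Gamma_R)$.} Property (V2) follows from Lemma \ref{lem:basic}(1), and $(\V M)_{[\mu]}$ is the multiplicity module of $\Delta(\mu)$. By Lemma \ref{lem:dvr}, Verma modules over $R_\p$ from different $\p$-components have no extensions. So $M_\p$ decomposes along the $\p$-components. On a component with two vertices, (V1) follows from \eqref{eq:ext} and the same lemma.

\textit{Step 2: $\V$ is fully faithful.} A morphism $\V M\to\V M'$ comes from a unique morphism $M_\K\to M'_\K$. The functional $\psi$ vanishes on the image of the induced map $M\to M'_\K/M'$. If this image were nonzero, it would contain a nonzero singular vector, contradicting \eqref{eq:inj}. So $M$ is mapped into $M'$.

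\textit{Step 3: $\V$ is essentially surjective.} Let $X\in\sV(\Gamma_R)$, and let $\nu$ have minimal height in its support. Put $F=X_{[\nu]}$. By induction on the size of the support, the kernel of $X\to F$ is $\V M$ for some $M$. The lattice $X$ is determined by a map $\xi':F\to\V M\otimes\K/R$. By \eqref{eq:inj} and \eqref{eq:ext}, it suffices to show that $\xi'(y)\in\psi(D_\nu(M))$ for each $y\in F$.

This holds after localization at any $\p$ of height one. Indeed, by (V1), $\xi'(y)$ vanishes at $\p$ unless the $\p$-component of $\nu$ contains a second vertex $\mu>\nu$ of the support. In that case $\xi'(y)$ is killed by the label, and it lies in the summand coming from the copies of $\Delta(\mu)$ in $M_\p$. So Lemma \ref{lem:dvr} applies.

Now let $C$ be the cokernel of the map $\Psi$ in Corollary \ref{cor:split}. The condition $\xi'(y)\in\psi(D_\nu(M))$ says that $(\xi'(y),0)$ has zero image in $C\otimes\K/R$. Since $C$ is projective and $R$ is normal, $C\otimes\K/R$ embeds in $\prod_\p C\otimes\K/R_\p$. So the local statements imply the global one.

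\textit{Step 4: exactness.} A short complex in $\sO^\Delta_R$ is exact if and only if it is exact on all multiplicity modules. This follows by induction, on splitting off the submodules generated by a weight of maximal height.
\end{proof}

\begin{cor}\label{cor:compare}
Let $R$ be regular, local and generic, with residue field $k$. Then $\sO_R$ and $\sO_k$ are direct sums of blocks $\sO^\Gamma_R$ and $\sO_k^\Gamma$, indexed by the components $\Gamma$ of $\Gamma_R$.

Suppose that $R$ is also generic for a second root system. An isomorphism between components for the two root systems, preserving orientations and labels up to units, induces equivalences of the corresponding blocks over $R$ and over $k$. These equivalences match the Verma modules.
\end{cor}

\begin{proof}
Theorem \ref{thm:V} gives both statements for modules with a Verma flag. By Lemma \ref{lem:basic}(3) they pass to the derived categories, compatibly with $D^{\le0}$, and hence to the hearts. Everything is $R$-linear, and $\sO_k$ is the full subcategory of $\sO_R$ killed by the maximal ideal.
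\end{proof}

\section{Coherent model}\label{s5}
From now on $\chi=(\zeta,t):\sR\to k$ is a parameter with $\zeta$ a root of unity.

\subsection{Type of a block}\label{ss:type}
Call a hyperplane $H$ \textit{integral} if $\chi(e^{\gamma_H})=1$. Since $s_H\gamma_{H'}\in\gamma_{H'}+\Z\gamma_H$, the set of integral hyperplanes is stable under its own reflections. Let $\sW$ be the group that they generate.

The directions $\beta$ of the integral hyperplanes form a root subsystem of $\Phi$, and we give it the positive system inherited from $\Phi$. For each such $\beta$, the admissible values of $n$ form a coset of $l_\beta\Z$. Fix a rational point $v_0$ that lies on one integral hyperplane for each simple root of the subsystem. Applying reflections, we see that $v_0$ lies on an integral hyperplane of every direction. So the integral hyperplanes are
\begin{equation}\label{eq:walls}
\langle v-v_0,\alpha^\vee\rangle=m,\qquad\alpha\in\Phi^*,\quad m\in\Z.
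\end{equation}
Their stability under $\sW$ shows that $\Phi^*$ is a root system with affine Weyl group $\sW$.

Let $A_0$ be the alcove on which $0<\langle v-v_0,\alpha^\vee\rangle<1$ for all positive $\alpha\in\Phi^*$. Let $\mathcal S$ be the set of reflections in its walls. If $R$ is a generic local ring that specializes to $\chi$, the components of $\Gamma_R$ are the $\sW$-orbits in $Q$. Such an orbit is $\Gamma=\sW p$ for a unique $p\in\overline{A_0}$. The stabilizer of $p$ is a finite group $W_J$ with $J\subset\mathcal S$.

Thus $\Gamma$ has vertex set $\sW/W_J$. Its edges join $x$ to $s_Hx\ne x$ for integral $H$, and they point to the positive side of $H$. This is the \textit{semi-infinite} orientation. As an oriented graph, $\Gamma$ depends only on the type $(\Phi^*,J)$.

\subsection{Independence of the root of unity}
\begin{thm}\label{thm:coh}
Over $\C$, any two blocks of the same type are equivalent, by an equivalence that matches the Verma modules. If $J=\emptyset$, then $(\sO^\Gamma_\chi)^{\oplus\mathrm e}\simeq\Coh^{G^*}(\pi^*\mathsf A)$.
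\end{thm}

\begin{proof}
The substitution $e^\lambda\mapsto\chi(e^\lambda)\exp(\lambda)$ identifies the completion of $\sR\otimes\C$ at $\chi$ with the completed symmetric algebra $\widehat S(\rL_\C)$. For integral $H$, the label $f_H$ becomes a unit times $\gamma_H$. It is therefore a unit times the function $\langle v-v_0,\alpha^\vee\rangle-m$ from \eqref{eq:walls}.

These functions span a subspace $V\subset\rL_\C$. The space $V$, together with these functions, depends only on $\Phi^*$. The completion is a power series ring over $\widehat S(V)$, and adjoining further variables keeps it generic. So two blocks of the same type deform over one ring $\widehat S(V)[[y_1,\dots,y_n]]$, with the same labels up to units. Corollary \ref{cor:compare} gives the first claim.

For the second claim, take the hybrid quantum group of $G^*$ at a root of unity of large prime order $l$. By \cite[Thm.~A]{Si}, its principal block, graded by the weight lattice, is equivalent to $\Coh^{G^*}(\pi^*\mathsf A)$. This category splits according to the $\mathrm e$ cosets of the root lattice. Each summand is a block in our sense, with root system $l\Phi^*\cong\Phi^*$ and trivial stabilizer. By the first claim, each summand is equivalent to $\sO^\Gamma_\chi$.
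\end{proof}

\section{Affine Hecke category}\label{s6}
In this section $k$ is an arbitrary field.

\subsection{Soergel bimodules}\label{ss:hecke}
For $s\in\mathcal S$ with wall $H$, let $\gamma_s=\pm\gamma_H$ be positive on $A_0$. Put $\rP=\rL\oplus\bigoplus_{s\in\mathcal S}\Z\varpi_s$. Define $\gamma_s^\vee\in\Hom(\rP,\Z)$ on $\rL$ by $s\lambda=\lambda-\langle\lambda,\gamma_s^\vee\rangle\gamma_s$, and set $\langle\varpi_{s'},\gamma_s^\vee\rangle=\delta_{ss'}$. This is a Kac--Moody root datum with linearly independent coroots. So $\sW$ acts on $\rP$, and it acts faithfully both on $\rL$ and on the span of the coroots.

Let $R$ be the completion of $k[\rP]$ at the augmentation ideal. It is a generic $\sR$-algebra via $e^\lambda\mapsto\chi(e^\lambda)e^\lambda$. For integral $H$ we have $f_H=e^{\gamma_H}-1$, and the elements $a-s_H(a)$, $a\in R$, generate the ideal $(f_H)$.

Write $R^J$ for the invariants of $W_J$. Write $R_x$ for the bimodule $R$ with right action twisted by $x\in\sW$. The root datum $(\rP,\{\gamma_s\}_{s\in J})$ has simply connected derived group. We use the following standard facts, which hold over $\Z$ and pass to the completion \cite{St2}, \cite[\S1]{KL}, \cite{KK}; see also \cite{BR,Eb}.
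\begin{itemize}
\item The ring $R$ is finite free over $R^J$, and $\Hom_{R^J}(R,R^J)\cong R$ as $R$-modules.
\item The bimodule $R\otimes_{R^J}R$ is the completed equivariant $K$-theory of the finite flag variety. The Schubert cells filter it with subquotients $R_w$, $w\in W_J$, along any total order that refines the Bruhat order.
\end{itemize}

Put $B_s=R\otimes_{R^s}R$. Let $\rS_J$ be the category of direct summands of finite sums of bimodules $B_{s_1}\otimes_R\cdots\otimes_RB_{s_m}$, regarded as $(R,R^J)$-bimodules. Let $\overline\rS_J$ have the same objects, and morphism spaces $k\otimes_R\Hom$. In characteristic zero, the exponential identifies $R$ with $\widehat S(\rP_k)$, and we recover the usual completed singular Soergel bimodules.

There are exact sequences $0\to R\to B_s\to R_s\to0$ and $0\to R_s\to B_s\to R\to0$. They give the Rouquier complexes \cite{Rou}
$$C_s^-=[R\to B_s],\qquad C_s^+=[B_s\to R],$$
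with $B_s$ in degree $0$. Given $y\in\sW$, choose a gallery from $A_0$ to $yA_0$, of type $(s_1,\dots,s_m)$. The \textit{Wakimoto complex} of $y$ (compare \cite{AB}) is
$$C^{\pm}_{s_1}\otimes_R\cdots\otimes_RC^\pm_{s_m}\in\Kb(\rS_J).$$
The sign is $+$ at the steps that cross to the positive side of a hyperplane, and $-$ at the other steps.

\begin{thm}\label{thm:hecke}
For a block $\Gamma=\sW p$ of type $(\Phi^*,J)$ there are equivalences
$$\Kb(\rS_J)\xs\Db(\sO^\Gamma_R),\qquad\Kb(\overline\rS_J)\xs\Db(\sO^\Gamma_\chi).$$
They send the Wakimoto complex of $y$ to $\Delta(yp)$.
\end{thm}

\subsection{Translation functors}
We use several orientations of the graphs $\sW/W_J$. Let $a\in Q_{\mathbb R}$ lie on no hyperplane. The orientation $a$ makes each edge point to the side of its hyperplane that contains $a$. Along its edges, the function $\phi_a(v)=-|v-a|^2$ increases. Along the edges of the semi-infinite orientation $\infty$, the function $\phi_\infty=\hgt$ increases. Here a coset $xW_J$ is identified with the point $xp$, and for $J=\emptyset$ we may take any $p\in A_0$.

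For $o=a$ or $o=\infty$, let $\sV^o_J$ be the category of lattices for the orientation $o$. Theorem \ref{thm:V} identifies $\sV^\infty_J$ with the modules in $\sO^\Gamma_R$ that have a Verma flag.

On a lattice $X$, let $b\in R^J$ act on $X_\K^x$ by $x(b)$. Since $s_Hx(b)\equiv x(b)\bmod f_H$, property (V1) shows that this action preserves every $X\in\sV^o_J$. Different cosets give different maps $R^J\to\K$, by Galois theory. So $\sV^o_J$ is a full subcategory of the category of $(R,R^J)$-bimodules, and $R_x$ is the object of rank one at $x$.

\begin{lem}\label{lem:V1}
If $J=\emptyset$, every lattice that is stable under the right action of $R$ satisfies \textup{(V1)}.
\end{lem}

\begin{proof}
Let $\p$ have height one. Suppose that $x\ne y$ induce the same map $R\to R/\p$, and put $w=yx^{-1}$. Then $e^{w\lambda-\lambda}-1\in\p$ for all $\lambda\in\rP$. So $(w-1)\rP\subset\rL$ has rank one, say with generator $\nu$.

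If $\nu$ were a constant function, $w$ would fix all coroots, which is impossible. So $w$ fixes the zero set of $\nu$ pointwise. Hence $w=s_H$ for an integral $H$, and $f_H\in\p$.

By the Chinese remainder theorem, the image of $R_\p\otimes R$ in $\prod_xR_\p$, with $x$ running over the support, contains the idempotents of the $\p$-components. On a component $\{x,s_Hx\}$ it contains all pairs $(0,b-s_H(b))$, and therefore $(0,f_H)$.
\end{proof}

Let $\rT$ be the restriction of the right action from $R$ to $R^J$, and let $\rT'=-\otimes_{R^J}R$. These functors on bimodules are biadjoint.

\begin{lem}\label{lem:T}
For every orientation $o$, the functors $\rT:\sV^o_\emptyset\to\sV^o_J$ and $\rT':\sV^o_J\to\sV^o_\emptyset$ are well defined and exact.
\end{lem}

\begin{proof}
Order the cosets by the value of $\phi_o(xp)$, breaking ties arbitrarily. Then order each coset compatibly with its own edges. The resulting total order on $\sW$ is compatible with $o$. Indeed, if $x$ and $s_Hx$ lie in different cosets, then $xp$ and $xA_0$ lie on the same side of $H$.

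The functor $\rT$ coarsens the grading, so it preserves (V1). In the order just chosen, $(\rT X)_{[xW_J]}$ is an iterated extension of the $X_{[y]}$ with $y\in xW_J$. This gives (V2) and exactness.

The lattice $\rT'Y$ satisfies (V1) by Lemma \ref{lem:V1}. It is filtered by the bimodules $Y_{[xW_J]}\otimes_RR_x\otimes_{R^J}R$. Choose $x$ to be the lowest element of its coset. Then $w\mapsto xw$ identifies the Bruhat graph of $W_J$ with the oriented graph on $xW_J$. So the Schubert filtration gives (V2) and exactness.
\end{proof}

In particular, $-\otimes_RB_s$ is an exact self-adjoint endofunctor of $\sV^o_\emptyset$. So each $B\in\rS_J$ gives an exact functor $-\otimes_RB:\sV^o_\emptyset\to\sV^o_J$. For $x\in\sW$ we obtain
$$\mathfrak F^o_x=R_x\otimes_R-:\ \Kb(\rS_J)\longrightarrow\Db(\sV^o_J).$$
If $xs$ is below $x$, the sequence $0\to R_x\to R_x\otimes B_s\to R_{xs}\to0$ is admissible. If $xs$ is above $x$, the sequence $0\to R_{xs}\to R_x\otimes B_s\to R_x\to0$ is admissible. Tensoring these sequences with objects of $\rS_J$ gives
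\begin{equation}\label{eq:step}
\mathfrak F^o_{xs}\cong\mathfrak F^o_x\circ(C_s^\pm\otimes_R-),
\end{equation}
with sign $+$ if $xs$ is above $x$ and sign $-$ otherwise.

\subsection{Bruhat orientations}
\begin{prop}\label{prop:finite}
Let $a\in Q_{\mathbb R}$ lie on no hyperplane, and let $x\in\sW$.
\begin{enumerate}
\item The functor $\mathfrak F^a_x$ is fully faithful.
\item Suppose that some gallery from $x$ to $y$ descends at every step for the orientation $a$. Then $\Ext^i_{\sV^a_J}(R_x\otimes B,R_y)=0$ for all $B\in\rS_J$ and $i>0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $wA_0$ be the alcove that contains $a$. Every edge at $w$ points to $w$. So $\Hom(R_w,X)=X_{[w]}$, and $R_w$ is projective in $\sV^a_\emptyset$. The functors $\rT$ and $\rT'$ have exact right adjoints. Hence $R_w\otimes B$ is projective for all $B\in\rS_J$, and $\mathfrak F^a_w$ is fully faithful.

Take $J=\emptyset$ and apply \eqref{eq:step} to the gallery $w,ws,w$. This gives $C_s^-\otimes C_s^+\cong R$ in $\Kb(\rS_\emptyset)$. Exchanging the left and right actions gives $C_s^+\otimes C_s^-\cong R$. So $C_s^\pm\otimes-$ is an auto-equivalence of $\Kb(\rS_J)$ for every $J$, and (1) follows from \eqref{eq:step} along a gallery from $w$ to $x$.

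In (2), we have $R_y\cong\mathfrak F^a_x(C^-_{s_1}\otimes\cdots\otimes C^-_{s_m})$ by \eqref{eq:step}. This complex lives in degrees $\le0$, so (2) follows from (1).
\end{proof}

\subsection{Passage to the semi-infinite orientation}
Let $a$ move to infinity along a ray in the direction of the gradient of $\hgt$, avoiding the hyperplanes. Fix a finite set of vertices. For $a$ far enough, the orientations $a$ and $\infty$ agree on this set, and $\hgt v>\hgt v'$ implies $\phi_a(v)>\phi_a(v')$ there.

\begin{prop}\label{prop:limit}
Let $X,Y\in\sV^\infty_J$. For $a$ far enough, $\Ext^i_{\sV^\infty_J}(X,Y)\cong\Ext^i_{\sV^a_J}(X,Y)$ for all $i$.
\end{prop}

\begin{proof}
Choose $c$ that bounds the heights of both supports. Let $I$ be the set of $v\in\Gamma$ with $\hgt v\le c$ that dominate some element of these supports. This set is finite. For $u\in I$, the module $P^c(u)$ is supported in $I$, and $X$ has a finite resolution by sums of such modules. By \eqref{eq:trunc}, this resolution computes $\Ext_{\sV_J^\infty}(X,Y)$. For $a$ far, it is also admissible in $\sV^a_J$. So it suffices to prove that
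\begin{equation}\label{eq:acyclic}
\Ext^i_{\sV^a_J}(P^c(u),R_y)=0\qquad\text{for }u,y\in I,\ i>0,\ a\text{ far}.
\end{equation}

Choose representatives in $\sW$ for the elements of $I$. Let $x$ be the translation by a large multiple of the sum of the positive roots of $\Phi^*$. Minimal galleries from $x$ to the chosen representatives then descend at every step for $\infty$, and hence also for far $a$. Let $(s_1,\dots,s_m)$ be the type of the gallery to $u$, and put
$$M=\rT(R_x\otimes B_{s_1}\otimes\cdots\otimes B_{s_m}).$$
Composing the admissible surjections $R_{x'}\otimes B_s\to R_{x's}$ along the gallery gives an admissible surjection $M\to R_u$.

Let $0\to M'\to M\to M''\to0$ be the truncation in $\sV^\infty_J$ with $M''$ supported in heights $\le c$ and $M'$ supported in heights $>c$. For $a$ far, this sequence is admissible in $\sV^a_J$, and $\phi_a$ is larger on the support of $M'$ than on $I$. By \eqref{eq:trunc}, $\Ext^*_{\sV_J^a}(M',R_y)=0$ for $y\in I$. Proposition \ref{prop:finite}(2) now gives
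$$\Ext^i_{\sV^a_J}(M'',R_y)=0\qquad\text{for }y\in I,\ i>0.$$

The kernel of $P^c(u)\to R_u$ is supported in $I$. So the surjection $M''\to R_u$ lifts to a morphism $M''\to P^c(u)$. Regard it as a morphism in $\sO^{\le c}_R$. There $P^c(u)$ is a projective cover of $\Delta(u)$, so the lift is surjective and splits. Thus $P^c(u)$ is a direct summand of $M''$, which proves \eqref{eq:acyclic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
By Propositions \ref{prop:finite}(1) and \ref{prop:limit}, objects of $\rS_J$ have no higher extensions in $\sV^\infty_J$. So $\mathfrak F^\infty_1$ is fully faithful. By \eqref{eq:step}, it sends the Wakimoto complex of $y$ to $R_y=\V\Delta(yp)$. These objects generate $\Db(\sV^\infty_J)$, which is $\Db(\sO^\Gamma_R)$ by Lemma \ref{lem:basic}(3). This proves the first equivalence.

Now regard $B,B'\in\rS_J$ as objects of $\sO^{\le c}_R$, for any large $c$. Choose a finite projective resolution $P_\bullet\to B$ there. Then $\Hom(P_\bullet,B')$ is a bounded complex of finite free $R$-modules in degrees $\ge0$, with cohomology only in degree $0$. Such a complex splits. Its reduction to $k$ computes $\Ext(B_k,B'_k)$ in $\sO^{\le c}_\chi$, by Lemma \ref{lem:basic}(2).

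Letting $c$ grow, we find that $\Hom(B_k,B'_k)=k\otimes_R\Hom(B,B')$ and that the higher extensions in $\sO_\chi$ vanish. So $\Kb(\overline\rS_J)\to\Db(\sO^\Gamma_\chi)$ is fully faithful. Its image contains the Verma modules, and they generate by Lemma \ref{lem:basic}(3).
\end{proof}

\section{Multiplicities}\label{s7}

\begin{thm}\label{thm:mult}
Let $k=\C$ and let $\Gamma=\sW p$ be any block. If $x,y\in\sW$ and $y$ is the lowest element of $yW_J$, then $[\Delta(xp):L(yp)]=q_{w_0x,w_0y}(1)$.
\end{thm}

\begin{proof}
Keep the ring $R$ of Section \ref{s6}. Let $c$ be large, and put $P=P^c(yp)$. By Lemma \ref{lem:basic}(2), $\Hom(P,\Delta(xp))$ is free over $R$ and commutes with base change. Computing its rank over $\K$ and over $\C$ gives the reciprocity
\begin{equation}\label{eq:BGG}
\operatorname{rank}P_{[xW_J]}=[\Delta(xp):L(yp)].
\end{equation}

The ring $R$ is a power series ring over $\widehat S(V)$. So, as in the proof of Theorem \ref{thm:coh}, the category $\sV^\infty_\emptyset$ comes from a regular block for $G^*$ at a large prime order $l$. By \cite[Thm.~C and \S7.2]{Si}, the multiplicity of $L(y\bullet_l0)$ in the Verma module of highest weight $x\bullet_l0$ is $q_{w_0x,w_0y}(1)$.

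Let $\Omega\subset\sW$ be the downward closed set of all $w$ with $\hgt(wp)\le c$. Truncate to $\Omega$ a projective cover $P^{c'}(y)$ from the regular block, with $c'$ large. The result $P'$ is projective in $\sV(\Omega)$, has a local endomorphism ring, and has an admissible surjection onto $R_y$. These properties determine it up to isomorphism. By \eqref{eq:BGG} for the regular block, $P'_{[x]}$ has rank $q_{w_0x,w_0y}(1)$.

We claim that $\rT'P\cong P'$. The object $\rT'P$ is projective in $\sV(\Omega)$, because $\rT$ is exact. It has admissible surjections $\rT'P\to R_y\otimes_{R^J}R\to R_y$, because $y$ is lowest in its coset. By adjunction,
$$\End(\rT'P)=\End(P)\otimes_{R^J}R.$$
This ring is finite over the local ring $\End(P)$. Its quotient by the radical of $\End(P)$ is the local ring $\C\otimes_{R^J}R$, so it is local. This proves the claim.

Finally, $(\rT'P)_{[x]}$ and $P_{[xW_J]}$ have the same rank, and \eqref{eq:BGG} completes the proof.
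\end{proof}

For regular blocks over $\C$, Theorem \ref{thm:coh} also transports the grading of \cite[\S7]{Si}. So the graded multiplicities are the polynomials $q_{w_0x,w_0y}(v)$ at every root of unity and for all weights.

\begin{thebibliography}{McG}

\bibitem[AB]{AB} S.~Arkhipov, R.~Bezrukavnikov, \textit{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

\bibitem[AJS]{AJS} H.~H.~Andersen, J.~C.~Jantzen, W.~Soergel, \textit{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \textit{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche, \textit{A topological approach to Soergel theory}, arXiv:1807.07614.

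\bibitem[CF]{CF} L.~Chen, Y.~Fu, \textit{An extension of the Kazhdan--Lusztig equivalence}, arXiv:2111.14606.

\bibitem[DK]{DK} C.~De Concini, V.~Kac, \textit{Representations of quantum groups at roots of $1$}, Progr. Math. 92, Birkh\"auser, 1990.

\bibitem[Eb]{Eb} J.~N.~Eberhardt, \textit{K-theory Soergel bimodules}, arXiv:2208.01665.

\bibitem[Fie]{Fie} P.~Fiebig, \textit{Sheaves on moment graphs and a generalization of Verma flags}, Adv. Math. 217 (2008).

\bibitem[Gai]{Gai} D.~Gaitsgory, \textit{A conjectural extension of the Kazhdan--Lusztig equivalence}, arXiv:1810.09054.

\bibitem[GY]{GY} K.~Goodearl, M.~Yakimov, \textit{Integral quantum cluster structures}, arXiv:2003.04434.

\bibitem[HL]{HL} X.~He, G.~Lusztig, \textit{A generalization of Steinberg's cross-section}, arXiv:1103.1769.

\bibitem[Kim]{Kim} Y.~Kimura, \textit{Quantum unipotent subgroup and dual canonical basis}, Kyoto J. Math. 52 (2012).

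\bibitem[KK]{KK} B.~Kostant, S.~Kumar, \textit{$T$-equivariant $K$-theory of generalized flag varieties}, J. Differential Geom. 32 (1990).

\bibitem[KL]{KL} D.~Kazhdan, G.~Lusztig, \textit{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).

\bibitem[Lan]{Lan} M.~Lanini, \textit{On the stable moment graph of an affine Kac--Moody algebra}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[Len]{Len} S.~Lentner, \textit{A Frobenius homomorphism for Lusztig's quantum groups over arbitrary roots of unity}, arXiv:1406.0865.

\bibitem[Los]{Los} I.~Losev, \textit{Quantum category O vs affine Hecke category}, arXiv:2310.03153.

\bibitem[LTV]{LTV} I.~Losev, A.~Tsymbaliuk, T.~Vu, \textit{On De Concini--Kac forms of quantum groups}, arXiv:2601.06696.

\bibitem[Lus]{Lus} G.~Lusztig, \textit{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[McG]{McG} K.~McGerty, \textit{Langlands duality for representations and quantum groups at a root of unity}, arXiv:0902.1485.

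\bibitem[Rou]{Rou} R.~Rouquier, \textit{Categorification of $\mathfrak{sl}_2$ and braid groups}, Contemp. Math. 406 (2006).

\bibitem[Sev]{Sev} A.~Sevostyanov, \textit{Regular nilpotent elements and quantum groups}, Comm. Math. Phys. 204 (1999).

\bibitem[Si]{Si} Q.~Situ, \textit{Category $\mathcal O$ for hybrid quantum groups and non-commutative Springer resolutions}, arXiv:2308.07028.

\bibitem[St1]{St1} R.~Steinberg, \textit{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[St2]{St2} R.~Steinberg, \textit{On a theorem of Pittie}, Topology 14 (1975).

\bibitem[Vu]{Vu} T.~Vu, \textit{Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category}, arXiv:2606.26331.

\bibitem[Ya]{Ya} R.~Yang, \textit{Twisted Whittaker category on affine flags and the category of representations of the mixed quantum group}, Compos. Math. 160 (2024).

\end{thebibliography}

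\end{document}
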